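# Planar maximum flow with many sources and sinks: an elementary O(n log n) algorithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borradaile, Klein, Mozes, Nussbaum and Wulff-Nilsen proved that a maximum flow with multiple sources and sinks in an $n$-vertex directed planar graph can be found in $O(n\log^3 n)$ time. We give an elementary proof, which also lowers the bound to $O(n\log n)$. The algorithm fixes the net outflows of the vertices greedily, one at a time, and reads each choice from a $3\times3$ table of dual distances. Apart from embedding and triangulation, its only subroutines are the Lipton–Tarjan separator algorithm and two ordinary runs of Dijkstra's algorithm.

## 1. Introduction

**Theorem.** Given an $n$-vertex directed planar graph with nonnegative real capacities and disjoint sets $S$ of sources and $T$ of sinks, a maximum flow from $S$ to $T$ can be computed deterministically in $O(n\log n)$ time.

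As usual, the input has $O(n)$ arcs. Capacities are only added, subtracted and compared, so integer capacities give an integer flow. In particular, a maximum matching in a bipartite planar graph can be found in $O(n\log n)$ time.

### Previous results

Miller and Naor [MN] posed the problem and solved special cases. Borradaile et al. [BKMNW] proved the bound $O(n\log^3 n)$. Gawrychowski and Karczmarz [GK] accelerated a data structure inside that algorithm and obtained $O(n\log^3 n/(\log\log n)^2)$, the best previous bound I know for real capacities. For one source and one sink, $O(n\log n)$ is due to Borradaile and Klein [BK]. For polynomially bounded integer capacities, there is also a randomized near-linear interior-point algorithm [DGG+].

The proof in [BKMNW] recursively solves a flow problem with up to six auxiliary terminals, and repairs the flow along a cycle separator in every call. It relies on four substantial tools:

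- planar single-source single-sink maximum flow;
- multiple-source shortest paths;
- the Fakcharoenphol–Rao implementation of Dijkstra's algorithm;
- a range-minimum structure for Monge matrices.

### What is new

The present proof uses none of these four tools and no lemma of [BKMNW]. A single greedy rule, proved correct by one exchange argument, replaces the recursive flow problems and their repair procedures (Section 3). We execute the rule in one traversal of a hierarchy of discs (Sections 4 and 6). The traversal needs one operation, gluing two distance tables, and this is Floyd–Warshall elimination with the rows kept on stacks (Section 5).

The new contributions are this reduction of the whole flow problem to one traversal, and the resulting time bound.

### Ideas from earlier work

The greedy rule is related to Edmonds' greedy algorithm [E]. It extends to the whole graph the vertex-by-vertex treatment of a separator in [JV, BKMNW]. Writing a flow as a tree flow plus a dual potential comes from [H, MN]. The final clean-up follows [JV, KNK, KN].

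Hierarchies of discs are the bond carvings of [ST]. Distance tables on a recursive decomposition, and alternately balancing size and boundary, appear in [FR]. Lemma 3 resembles separator recursions for spanning-tree congestion [K]. Storing a table row as intervals, each labelled by its last improvement, is an idea of [DPW]. Najar and Zabokritskiy [NZ] recently merged distance tables in quadratic time to compute planar shortest paths with negative lengths in $O(n\log n)$ time, so I claim no novelty for the bound in Lemma 5.

Everything we use beyond the standard facts of Section 2 is proved below.

## 2. Preliminaries

Each edge consists of two opposite *darts* $d,\bar d$, and each dart has a capacity $c(d)\ge0$. The reverse of an input arc has capacity $0$.

For a function $f$ on darts with $f(\bar d)=-f(d)$, let $\operatorname{out}_f(v)$ be its sum over the darts leaving $v$. Such a function is:

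- a *circulation* if all outflows are zero;
- a *pseudoflow* if $f\le c$;
- a *flow* if it is a pseudoflow with zero outflow at every vertex outside $S\cup T$.

The value of a flow is the total outflow of $S$. A path is *residual* if $f(d)<c(d)$ on all its darts.

**Normalization.** Delete loops, merge parallel edges, and add zero-capacity edges to obtain a simple plane triangulation on at least four vertices. Replace each vertex of degree $k$ by a $k$-cycle, attaching one of its edges to each cycle vertex in the embedding order. One vertex of the cycle inherits the role of source or sink, if any. Give each cycle dart a capacity equal to the total original capacity.

Flows in the new graph restrict to flows in the old one with the same value. Conversely, old flows extend by routing along the cycles. So, after linear time, we may assume that $G=(V,E)$ is simple, plane, 3-regular and 2-connected. From now on $n=|V|$.

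For $X\subseteq V$, let $\delta(X)$ be the set of edges with exactly one end in $X$, and let $k(X)=|\delta(X)|$. Call $X$ *connected* if $G[X]$ is. Call $X$ a **disc** if both $X$ and $V\setminus X$ are nonempty and connected.

The *nodes* of the dual graph are the faces of $G$. The dual arc $d^*$ goes from the face on the left of $d$ to the face on its right. For a function $\varphi$ on nodes, put
$$\partial\varphi(d)=\varphi(\operatorname{right}(d))-\varphi(\operatorname{left}(d)).$$
A function $\varphi$ *satisfies* a digraph with arc lengths if $\varphi(w)-\varphi(u)\le\ell$ for every arc $u\to w$ of length $\ell$. It satisfies a distance matrix $D$ if $\varphi(w)-\varphi(u)\le D[u,w]$ for all $u,w$.

We use four standard facts.

1. The circulations of $G$ are exactly the functions $\partial\varphi$.
2. If $X$ is a disc, the duals of $\delta(X)$ form a simple cycle $C(X)$, with $X$ on one side and $V\setminus X$ on the other.
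3. A strongly connected digraph is satisfied by some function if and only if it has no negative cycle. In that case the distances from any one node satisfy it.
4. (Lipton–Tarjan [LT].) In an $m$-vertex planar graph one can find, in $O(m)$ time, $O(\sqrt m)$ vertices whose removal leaves components with at most $2m/3$ vertices each.

## 3. The greedy rule

Give each vertex a *target* $b(v)$, equal to $+\infty$ for a source, $-\infty$ for a sink, and $0$ otherwise. Fix any order $v_1,\dots,v_n$ of the vertices, and let $F_0$ be the set of all pseudoflows.

> **Greedy rule.** For $i=1,\dots,n-1$, let $\beta_i$ be the point of
> $$I_i=\{\operatorname{out}_f(v_i): f\in F_{i-1}\}$$
> nearest to $b(v_i)$, and put $F_i=\{f\in F_{i-1}:\operatorname{out}_f(v_i)=\beta_i\}$.

Each $F_i$ is nonempty, compact and convex, so each $I_i$ is a nonempty closed bounded interval. Its points nearest to $+\infty$ and $-\infty$ are its maximum and minimum.

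Given $f$, call $v$ *low* if $\operatorname{out}_f(v)<b(v)$ and *high* if $\operatorname{out}_f(v)>b(v)$.

**Lemma 1.** If $f\in F_{n-1}$, no residual path leads from a low vertex to a high vertex.

*Proof.* Push a small amount along such a path. This changes the outflow only at the two ends, and moves both outflows toward their targets. If $v_i$ is the earlier end in our order, the new pseudoflow lies in $F_{i-1}$ and contradicts the choice of $\beta_i$. ∎

**Lemma 2.** From any $f\in F_{n-1}$ one can compute a maximum flow in $O(n\log n)$ time.

*Proof.* Let $A$ consist of the low vertices and all vertices reachable from them by residual paths. By Lemma 1, $A$ contains no high vertex. Hence $S\subseteq A$ and $T\cap A=\emptyset$. Nonterminals have outflow at most $0$ inside $A$ and at least $0$ outside $A$.

Every dart leaving $A$ is saturated. So no *positive* dart, meaning one with $f(d)>0$, enters $A$. We restore conservation while keeping this cut saturated, which makes the result a maximum flow.

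*Removing cycles.* Give $d^*$ the length $\max(f(d),0)$, compute the distances $\varphi$ from a node $o$ by Dijkstra's algorithm, and replace $f$ by $f-\partial\varphi$. Whenever $f(d)\ge0$ we have $0\le\partial\varphi(d)\le f(d)$, so values only move toward zero. Outflows are unchanged, so the cut stays saturated.

If a simple directed cycle of $G$ has $o$ on its left, the shortest-path tree contains $d^*$ for some dart $d$ of that cycle. Then $\partial\varphi(d)=\max(f(d),0)$, so $d$ is not positive after the subtraction. Repeat once with left and right exchanged. Now the positive darts form an acyclic graph.

*Returning excess.* Scan $A$ in reverse topological order. If the current vertex has negative outflow, reduce the flow on its entering positive darts until its outflow is zero. The tails of these darts lie in $A$ and have not been scanned, and their outflows only decrease. So every nonterminal of $A$ ends with outflow zero.

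Symmetrically, scan $V\setminus A$ in topological order and remove positive outflows by reducing leaving positive darts. Both scans take linear time, and neither touches the cut. ∎

It remains to execute the greedy rule quickly, in an order of our choice.

## 4. A hierarchy of discs

A *hierarchy* on a disc $X$ is a binary tree of discs with root $X$, in which the leaves are singletons and every other disc is the disjoint union of its two children. We first split the graph into connected pieces, and then fill their holes.

**Lemma 3.** Let $X$ be connected, with $|X|\ge2$ and nonnegative vertex weights $w$ of total $W$. In $O(|X|)$ time, $X$ can be split into two nonempty connected sets, each of weight at most $(2W+\max w)/3$, with $O(\sqrt{|X|})$ edges between them.

*Proof.* We first find a vertex $v$ and a partition of $X\setminus\{v\}$ into connected *branches*, each adjacent to $v$ and of weight at most $W/2$, with $O(\sqrt{|X|})$ edges between different branches. We do this recursively. The case of a single vertex is trivial.

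Fact 4 partitions $X$ into connected clusters of size at most $2|X|/3$, where each separator vertex is its own cluster. Since degrees are at most three, $O(\sqrt{|X|})$ edges join different clusters. Take a spanning tree of the graph of clusters, and a weighted centroid $K$ of this tree. Each subtree left by deleting $K$ has weight at most $W/2$ and is attached by its tree edge to a vertex of $K$. Add the subtree's weight to that vertex.

Recurse on $K$, whose total weight is now $W$, to get $v$ and its branches. A subtree attached at $u\ne v$ joins the branch of $u$. A subtree attached at $v$ becomes a new branch. Sizes fall geometrically in the recursion, which gives the bounds on time and on cut edges.

There are at most three branches, so the heaviest has weight between $(W-w(v))/3$ and $W/2$. Split it off. The rest of $X$ is connected through $v$. ∎

**Lemma 4.** For any vertex $r$, a hierarchy on $V\setminus\{r\}$ with $\sum_X k(X)^2=O(n\log n)$ can be built in $O(n\log n)$ time.

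*Proof.* **Pieces.** Split $V\setminus\{r\}$ recursively by Lemma 3, down to singletons, and call the resulting sets *pieces*. At even depths use unit weights. At odd depths let $w(u)$ be the number of edges of $\delta(X)$ at $u$, where $X$ is the piece being split.

Every two levels, sizes shrink to at most $5/6$ of their value. So the depth is $O(\log n)$, the time is $O(n\log n)$, and
$$k(X')\le k(X)+O(\sqrt{|X|})\quad\text{for every descendant }X'\text{ of a piece }X.\tag{1}$$

The children $X_1,X_2$ of $X$ satisfy $k(X_j)\le a_j+O(\sqrt{|X|})$ for some $a_1,a_2\ge0$ with $a_1+a_2\le k(X)$. At odd depths we can also take $a_j\le\frac23k(X)$, so that $a_1^2+a_2^2\le\frac23k(X)^2$.

Let $B_i$ be the Euclidean norm of the vector of values $k(X)$ at depth $i$. Pieces of equal depth are disjoint, so the triangle inequality gives
$$B_{i+1}\le B_i+O(\sqrt n)\quad(i\text{ even}),\qquad B_{i+1}\le\sqrt{2/3}\,B_i+O(\sqrt n)\quad(i\text{ odd}).$$
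Since $B_0=3$, we get $B_i=O(\sqrt n)$ for all $i$. Therefore
$$\sum_{\text{pieces }X}\bigl(k(X)^2+|X|\bigr)=O(n\log n).\tag{2}$$

**Filling holes.** For a piece $X$, call the component of $G-X$ containing $r$ its *outside*, and the other components its *holes*. Each of these components is adjacent to $X$, and no two are adjacent to each other. Hence the union $\widehat X$ of $X$ and its holes is a disc.

Name the children of $X$ so that $X_2$ is adjacent to the outside. Let $Y(X)$ be the union of $X_1$ and all holes of $X$ adjacent to $X_1$. Then:

- The holes of $X_1$ are the holes of $X$ not adjacent to $X_2$.
- The holes of $X_2$ are the holes of $X$ not adjacent to $X_1$, together with $Y(X)$ if $X_1$ is not adjacent to the outside.

The procedure Build$(X)$ receives hierarchies on the holes of $X$ and produces one on $\widehat X$. To *attach* one hierarchy to another means to give their roots a common parent. If $X$ is a singleton, it has no holes, by 2-connectivity, and becomes a leaf. Otherwise:

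1. Call Build$(X_1)$. To the result attach, one at a time, the holes of $X$ adjacent to both children. This gives a hierarchy on $Y(X)$.
2. Call Build$(X_2)$.
3. If $Y(X)$ was a hole of $X_2$, then $\widehat X_2=\widehat X$ and we are done. Otherwise attach $Y(X)$ to $\widehat X_2$, giving $\widehat X$.

Each set created by an attachment in step 1 is a disc. Indeed, it consists of $X_1$ and components of $G-X$ adjacent to $X_1$, while its complement consists of $X_2$ and components adjacent to $X_2$. The piece $V\setminus\{r\}$ has no holes, so Build$(V\setminus\{r\})$ produces a hierarchy on it.

**Cost.** By the two listed properties, every hole of a piece equals $Y(P)$ for some ancestor $P$ of that piece. So the set attached in any attachment made by the call for $X$ is $Y(P)$, where $P$ is $X$ or an ancestor of $X$. Charge the new disc to $P$. A set is attached only once, so each piece is charged at most once.

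The boundary of the new disc lies in $\delta(X_1)\cup\delta(X_2)$. By (1), its squared size is $O(k(P)^2+|P|)$. The leaves contribute $O(n)$, so (2) gives the claimed sum.

To implement Build$(X)$, pass it the edges of $\delta(X)$, grouped by the component of $G-X$ that they enter. The two listed properties give the groups for $X_1$ and $X_2$ in $O(|X|)$ time. The total time is $O(n\log n)$. ∎

## 5. Gluing distance tables

Give each vertex $v$ its own dual *triangle* $\Delta_v$. Its nodes are the three faces at $v$, and it has a private copy of $d^*$ for each of the six darts $d$ incident with $v$. These arcs have finite real lengths, chosen in Section 6. Put
$$H(X)=\bigcup_{v\in X}\Delta_v.$$

For a disc $X$, the graph $H(X)$ is strongly connected, and it is drawn in the closed region bounded by $C(X)$ on the side of $X$. If it has no negative cycle, its **table** $D_X$ is the matrix of distances in $H(X)$ between the nodes of $C(X)$, listed in cyclic order.

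**Lemma 5.** Let a disc $X$ be the disjoint union of discs $X_1,X_2$, and suppose $H(X)$ has no negative cycle. Put $N=k(X_1)+k(X_2)$. Given $D_{X_1}$ and $D_{X_2}$, in $O(N^2)$ time we can:

- **(a)** compute $D_X$;
- **(b)** extend any function satisfying $D_X$ to one satisfying both $D_{X_1}$ and $D_{X_2}$.

*Proof.* **The seam.** The sets $X_1$, $X_2$ and $V\setminus X$ are connected. They are pairwise adjacent, since the union of any two is connected. Along $C(X_1)$, the edges to $X_2$ and the edges to $V\setminus X$ cannot interleave, because these two disjoint connected sets lie on the same side of that cycle.

So the common edges of $C(X_1)$ and $C(X_2)$ form a path $s_0,\dots,s_m$ with $m\ge1$. The remaining edges form the simple cycle $C(X)$, so the two cycles share no other node. A face incident with both $X_1$ and $X_2$ lies on both cycles. Hence $H(X_1)$ and $H(X_2)$ share exactly the nodes $s_0,\dots,s_m$.

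Take separate copies of these two graphs and identify only their copies of $s_0$. Write $s_j'$ and $s_j''$ for the two copies of $s_j$, for $j\ge1$. The following list of $N$ entries lies in order around the outer face:
$$s_1',\dots,s_m',\quad\underbrace{s_m',\dots,s_0,\dots}_{\text{the nodes of }C(X)},\quad s_m'',\dots,s_1''.$$
The node $s_m'$ is deliberately listed twice. Each distance between entries is a given table entry, or a sum of two table entries through $s_0$.

Now perform $m$ steps. Each step identifies the nodes at the two ends of the list and deletes those two entries. This closes the seam one edge at a time. Throughout, the graph is plane and the list lies in order around its outer face. There is never a negative cycle, since closed walks map to closed walks of $H(X)$. At the end, the graph is $H(X)$ and the list is $C(X)$.

**One step.** Let the current list have positions $p,\dots,q$ and distance matrix $D$. For $p<u,w<q$, put
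$$\alpha(u)=\min(D[u,p],D[u,q]),\qquad\gamma(w)=\min(D[p,w],D[q,w]).$$
A simple path visits the identified node at most once, so the new distances are
$$D'[u,w]=\min\bigl(D[u,w],\ \alpha(u)+\gamma(w)\bigr).\tag{3}$$
An entry changes exactly when its *gain* $g(u,w)=D[u,w]-\alpha(u)-\gamma(w)$ is positive. We claim that
$$g(u',w')\ge g(u,w)\qquad\text{whenever }p<u'\le u<w\le w'<q.\tag{4}$$

Two paths whose ends interleave around a face must meet, and we can exchange their tails at a common node. For $w<w'$, apply this to a shortest path from $u$ to $w'$ and a path from $p$ or $q$ to $w$ of length $\gamma(w)$. This gives
$$D[u,w']+\gamma(w)\ge D[u,w]+\gamma(w').$$
For $u'<u$, apply it to a shortest path from $u'$ to $w'$ and a path from $u$ to $p$ or $q$ of length $\alpha(u)$. This gives
$$D[u',w']+\alpha(u)\ge D[u,w']+\alpha(u').$$
These inequalities say that $g(u,w)\le g(u,w')\le g(u',w')$, proving (4).

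**Implementation.** By (4), the entries above the diagonal that change form a staircase. We visit only its border. The entries below the diagonal are handled in the same way with the list reversed, and the diagonal stays zero.

Store the columns $u+1,\dots,q$ of row $u$ as a stack of *runs*, with the rightmost run on top. A run is an interval of columns together with a number $a$ and a pointer to an array $R$. It records that $D[u,w]=a+R[w]$ on that interval. Initially each stack has at most one run.

To perform a step, read $\alpha$ from the tops of the stacks, and compute the array $\gamma$ by expanding rows $p$ and $q$. Set $\theta=q$. Then, for $u=q-1$ down to $p+1$:

1. Remove the columns $\ge\theta$ from row $u$, by popping runs and shortening the top one.
2. While $\theta-1>u$ and $g(u,\theta-1)>0$, remove column $\theta-1$ from row $u$ and decrease $\theta$ by one. The entry tested is always in the top run.
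3. If $\theta<q$, push the run with interval $[\theta,q-1]$, number $\alpha(u)$ and array $\gamma$.

By (4), a column that changed in row $u+1$ also changes in row $u$. Also by (4), when the loop in item 2 stops, no column strictly between $u$ and $\theta$ changes. So this implements (3).

The pointer $\theta$ never increases during a step. A step therefore takes $O(N)$ time plus the number of pops, and it makes $O(N)$ pushes. All steps together take $O(N^2)$ time. Expanding the final rows proves (a).

**Extension.** For (b), undo the steps in reverse order. Suppose $\varphi$ satisfies $D'$. Set
$$\varphi(p)=\varphi(q)=\min_{p<u<q}\bigl(\varphi(u)+\alpha(u)\bigr),$$
and let $u_0$ attain the minimum. For $z\in\{p,q\}$ and $p<u,w<q$ we have
$$\varphi(z)-\varphi(u)\le\alpha(u)\le D[u,z],$$
$$\varphi(w)-\varphi(z)\le D'[u_0,w]-\alpha(u_0)\le\gamma(w)\le D[z,w].$$
Also $D[p,q],D[q,p]\ge0$, since the corresponding paths become closed walks. Finally $D'\le D$ on the remaining entries. So $\varphi$ satisfies $D$.

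Each undone step takes $O(N)$ time. At the end, $\varphi$ satisfies the initial matrix, which contains both given tables. The two entries for $s_m'$ have equal values because their mutual distances are zero, and $\varphi(s_j')=\varphi(s_j'')$ by construction. So $\varphi$ is the required extension. ∎

Write $\operatorname{Glue}(D_{X_1},D_{X_2})$ for the operation in (a).

## 6. Executing the greedy rule

### The order

Choose a vertex $r$ and build the hierarchy of Lemma 4. Give each of its discs an *exit dart*, from the top down. The root gets any dart into $r$. If a disc has exit dart $e$, the child containing the tail of $e$ becomes its *second* child and inherits $e$. The other child becomes its *first* child and gets any dart from itself into the second.

Number the leaves $v_1,\dots,v_{n-1}$ from first to last, and put $v_n=r$. The exit dart $e_i$ of $\{v_i\}$ leads to a later vertex. Hence $e_1,\dots,e_{n-1}$ form a spanning tree directed toward $r$.

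### Testing an outflow

Let $M=\sum_d c(d)$. Initially all arcs of all triangles have length $M$. We also keep an antisymmetric function $x$ on darts, initially zero and always zero off the tree. It need not respect the capacities.

> To **set $v_i$ to $t$**, choose $x(e_i)=-x(\bar e_i)$ so that $\operatorname{out}_x(v_i)=t$. Then give every arc $d^*$ of $\Delta_{v_i}$ the length $c(d)-x(d)$.

The dart $e_i$ is not incident with any earlier vertex. So earlier vertices keep their outflows, and their triangles still have the lengths $c-x$.

**Lemma 6.** Suppose $v_1,\dots,v_{i-1}$ have been set in turn to $\beta_1,\dots,\beta_{i-1}$, and then $v_i$ is set to $t$. Then $H(V)$ has no negative cycle if and only if $t\in I_i$.

*Proof.* Let $E_i$ be the set of edges incident with $v_1,\dots,v_i$. Its tree edges are exactly $e_1,\dots,e_i$.

If there is no negative cycle, let $\varphi$ satisfy $H(V)$. Put $f=x+\partial\varphi$ on $E_i$ and $f=0$ elsewhere. Then $f\le c$, and $f$ has the same outflows as $x$ at $v_1,\dots,v_i$. Hence $t\in I_i$.

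Conversely, let $f\in F_{i-1}$ have outflow $t$ at $v_i$. Sum the fundamental cycles of the tree, each weighted by the value of $f$ on its nontree edge. This gives a circulation $\partial\varphi$ that agrees with $f$ off the tree, and $|\partial\varphi|\le M$ everywhere.

Both $f-\partial\varphi$ and $x$ vanish off the tree, and they have equal outflows at $v_1,\dots,v_i$. By induction on $j$, they agree on $e_j$ for all $j\le i$. So $\partial\varphi=f-x\le c-x$ on the darts of $E_i$. Thus $\varphi$ satisfies the triangles that have been set. It also satisfies all the others, whose lengths are $M$. Hence there is no negative cycle. ∎

In particular, as long as we follow the greedy rule, $H(V)$ has no negative cycle and Lemma 5 applies.

Moreover, **the $3\times3$ table $D_{V\setminus\{v_i\}}$ determines $\beta_i$ in constant time.** View the table as a complete digraph on its three nodes, and add the arcs of $\Delta_{v_i}$ with $v_i$ set to $t$. This small graph has a negative cycle exactly when $H(V)$ does. It has $O(1)$ simple cycles, and each has length $a$, $a+t$ or $a-t$ for a known number $a$. Requiring these lengths to be nonnegative gives the interval $I_i$, and hence $\beta_i$.

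### The traversal

Compute and store $D_X$ for every disc of the hierarchy, from the bottom up, using the initial lengths. Then call Visit$(V\setminus\{r\},D_{\{r\}})$.

```
Visit(X, Out):                    // Out is the current table of V \ X
    if X = {v_i}:
        compute β_i from Out, and set v_i to β_i
        recompute D_X from the triangle of v_i
    else, with first child X1 and second child X2:
        Visit(X1, Glue(Out, D_X2))
        Visit(X2, Glue(Out, D_X1))
        D_X := Glue(D_X1, D_X2)
```

The complement of a disc is a disc, and $V\setminus X_1$ is the disjoint union of $V\setminus X$ and $X_2$. So the first gluing is an instance of Lemma 5, and likewise the second.

The table of a disc depends only on the triangles of its own vertices. Therefore `Out` stays valid throughout the call, the initial $D_{X_2}$ is still valid at the first gluing, and the updated $D_{X_1}$ is valid at the second. By induction, the traversal sets $v_1,\dots,v_{n-1}$ to $\beta_1,\dots,\beta_{n-1}$, and it leaves every stored table correct for the final lengths.

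### Proof of the Theorem

Run the traversal. Let $\varphi$ be any row of the final table $D_{V\setminus\{r\}}$. It satisfies that table by the triangle inequality.

Extend $\varphi$ down the hierarchy by Lemma 5(b). The extensions inside two siblings cannot conflict, since their graphs share only the seam, where $\varphi$ has already been fixed. At the leaves, $\varphi$ satisfies $\Delta_v$ for every $v\ne r$.

Every edge has an end other than $r$, so $\partial\varphi\le c-x$ on all darts. Thus $f=x+\partial\varphi$ is a pseudoflow with $\operatorname{out}_f(v_i)=\beta_i$ for all $i<n$. That is, $f\in F_{n-1}$. Lemma 2 turns it into a maximum flow.

Each internal disc, with children $X_1,X_2$, causes a constant number of applications of Lemma 5. Since $k(X)\le k(X_1)+k(X_2)$, each costs $O(k(X_1)^2+k(X_2)^2)$. By Lemma 4, these costs sum to $O(n\log n)$. Building the hierarchy and applying Lemma 2 also take $O(n\log n)$ time. ∎
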